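\documentclass[pra,aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\d{{\,\rm d}}
\def\veps{\varepsilon}

\begin{document}

\title{Variational and exact ground state energies of dense homogeneous Bose systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We consider bosons with a fixed, smooth, rapidly decaying pair interaction of nonnegative Fourier transform, in any dimension and in the thermodynamic limit. We prove that at high density $\rho$ Bogoliubov's formula gives the exact ground state energy density up to an error $O(\rho^{-1/2+\veps})$, for every $\veps>0$. The absolute error thus tends to zero, while the energy density grows as $\rho^2$. In particular, the term following the two known ones is $c_B\rho^{1/2}$ with an explicit $c_B$. The result extends to couplings $\lambda$ between $\rho^{-1}$ and $\rho^{1-\delta}$, with error $O(\rho^\veps\sqrt{\lambda/\rho})$. For nonnegative interactions we also solve the variational problem over pairing product states to third order. Their third term is $c_*\rho^{2/3}$ with $c_*>0$, so they miss the true one. Their uncondensed density is asymptotic to a constant times $\rho^{1/3}$, whereas that of the true ground state is at least of order $\rho^{1/2}$.

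\vspace{2mm}\noindent PACS: 03.75.Hh, 05.30.Jp
\end{abstract}
\maketitle

\section{Introduction}

Bogoliubov's theory \cite{Bog} predicts the ground state energy of an interacting Bose gas in closed form, and it is an old problem to decide when the prediction is right. At low density it has to be corrected by introducing the scattering length. The resulting Lee-Huang-Yang formula is now a theorem \cite{YY,FS,BBCOS}. Lieb \cite{Lieb} argued in 1963 that the uncorrected theory belongs instead to high densities. For an interaction $\varphi$ with Fourier transform $v\geq0$ his argument gives the energy density
\be\label{two}
\tfrac12v(0)\rho^2-\tfrac12\varphi(0)\rho+o(\rho).
\ee
Bogoliubov's energy has since been justified for the charged gas \cite{LS}, in mean-field limits \cite{Sei,DN}, and in limits where the interaction becomes weak and its range is scaled with the density \cite{GS,BS}. For a fixed short-range interaction at high density we know of no earlier determination of the term that follows (\ref{two}).

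The traditional variational approach uses the pairing product states of Valatin and Butler \cite{VB}, Girardeau and Arnowitt \cite{GA}, and Nozi\`eres and Saint James \cite{NStJ}. S\"ut\H o and Sz\'epfalusy \cite{SS} compared the quasiparticle bases built on such states for $\varphi\geq0$ and $v\geq0$. Assuming uniqueness of the minimizer, they found that a quasiparticle vacuum with a coherent zero mode is the best choice. For large chemical potential $\mu$ they obtained $\rho=[\mu+\varphi(0)/2]/v(0)+o(1)$ in this state. By optimizing over a one-parameter family they also found an uncondensed density of order $\mu^{1/3}$. The energy of these states is the zero-temperature functional studied by Napi\'orkowski, Reuvers and Solovej \cite{NRS}. Mokrza\'nski and Pa\l uba \cite{MP} proved (\ref{two}) for its minimum, with an error $O(\rho^{2/3}\ln^6\rho)$ in three dimensions if $v$ decays exponentially. They left the third term open.

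In Section III we find this third term and its constant, and we prove the $\rho^{1/3}$ law for unrestricted minimizers. Our main result, Theorem 2 in Section IV, concerns the full Hamiltonian. It shows that Bogoliubov's formula contains every term of the true energy density that does not vanish as $\rho\to\infty$. The minimum over pairing states lies above it by an amount of order $\rho^{2/3}$.

The proof of Theorem 2 does not use Bose-Einstein condensation. For the upper bound we start from the Jastrow function of the collective-variable theory \cite{BZ} and use the stochastic-control form of the variational principle \cite{Hol,BD}. We correct the Jastrow drift so that the relevant density modes obey exactly linear equations. For the lower bound we use Puff's third-moment sum rule \cite{Puff}. Moment inequalities of this kind are familiar from helium \cite{Bor}, and Mermin \cite{Mer} bounded the energy of the classical plasma through a lower bound on its structure factor. What we add is a path of interactions along which the unknown term of the sum rule is absorbed.

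\section{Preliminaries}

We work in dimension $d\geq1$, set $\hbar=2m=1$, and write $\int_k$ for $\int\d k/(2\pi)^d$. Throughout, $\varphi$ is a real even Schwartz function and
\be
v(k)=\int\varphi(x)e^{-ik\cdot x}\d x\geq0,\qquad v(0)>0 .
\ee
Fix $\kappa\in(0,1]$ such that $v\geq v(0)/2$ for $|k|\leq\kappa$. On the torus of side $L$ and volume $V=L^d$ consider $N=\rho V$ bosons with the Hamiltonian
\be
H=-\sum_j\Delta_j+\lambda\sum_{i<j}\varphi_L(x_i-x_j),
\ee
where $\varphi_L$ is the periodization of $\varphi$. Let $E$ be its lowest eigenvalue. The case of a fixed interaction is $\lambda=1$.

We use a momentum cutoff $K=\rho^\alpha$, where $\alpha>0$ is as small as needed. The notation $a\lesssim b$ means $a\leq CK^pb$, where $p$ depends only on $d$. Constants $C,c>0$ never depend on $\rho$, $\lambda$ or $L$, and $\rho$ is always large. A quantity is \emph{negligible} if it is smaller than every power of $1/\rho$. The tail of $v$ beyond $K$ is negligible.

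\subsection{Pairing product states}

Let $\lambda=1$. A pairing state is described by $h(k)=\langle a_k^*a_k\rangle$ and a real $\chi(k)=\langle a_ka_{-k}\rangle$, subject to
\be
h\geq0,\qquad\chi^2\leq h(h+1),\qquad\rho'=\int_kh\leq\rho .
\ee
With $\rho_0=\rho-\rho'$, its energy density in infinite volume is \cite{SS,NRS}
\be\label{func}
\cE=\tfrac12v(0)\rho^2+\int_kk^2h+\rho_0\int_kv\,(h+\chi)+\tfrac12[Q(h)+Q(\chi)],
\ee
where
\be
Q(f)=\int_k\int_{k'}v(k-k')f(k)f(k')=\int\varphi(x)|\check f(x)|^2\d x .
\ee
Let $e_P(\rho)$ be the infimum of $\cE$. If $\varphi\geq0$, then $Q^{1/2}$ is a seminorm on $L^1+L^2$, a space that contains $h$ and $\chi$.

\subsection{Density modes}

Let $\nu=\sum_j\delta_{x_j}$ and $\nu_k=\sum_je^{-ik\cdot x_j}$ for $k\in(2\pi/L)\Z^d$. For a real even summable $w$ put
\be
H[w]=-\sum_j\Delta_j+U[w],\qquad U[w]=\frac1{2V}\sum_{k\neq0}w(k)|\nu_k|^2,\qquad f[w]=\frac1V\inf{\rm spec}\,H[w].
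\ee
Then
\be\label{Ef}
E/V=\tfrac12\lambda v(0)\rho^2-\tfrac12\lambda\varphi_L(0)\rho+f[\lambda v].
\ee
The ground state of $H[w]$ without any symmetry restriction is unique and positive. It is therefore bosonic and translation invariant, and trial functions need not be symmetric.

In a given state let $\tau$ be the kinetic energy per volume, and let $S(k)=\langle|\nu_k|^2\rangle/N$ for $k\neq0$, with the convention $S(0)=0$. Then
\be\label{triv}
\frac{\langle H[w]\rangle}V=\tau+\frac\rho{2V}\sum_kw(k)S(k),\qquad f[w]\leq\frac\rho{2V}\sum_{k\neq0}w(k),
\ee
the inequality coming from the constant function. We abbreviate
\be
\sigma_0=\frac1V\sum_{|k|\leq\kappa}S(k),\qquad\sigma=\frac1V\sum_{|k|\leq2K}S(k).
\ee

We need two auxiliary functions. The first, $\zeta(k)$, is smooth and radial, equals 1 for $|k|\leq1$ and vanishes for $|k|\geq2$. The second, $m(x)$, is the convolution of $(1+|x|)^{-d-1}$ with the square of a nonzero real Schwartz function whose Fourier transform is supported in $|k|\leq\kappa/2$. Thus $m$ is comparable to $(1+|x|)^{-d-1}$, $|\nabla m|\leq Cm$, and $\hat m(k)=0$ for $|k|>\kappa$. Functions on $\R^d$ are periodized when used on the torus. The smoothed density $n=m*\nu$ has spatial mean $\bar n=\rho\hat m(0)$, and Parseval's identity gives
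\be\label{nvar}
\frac1V\int\langle(n(x)-\bar n)^2\rangle\d x\leq C\rho\,\sigma_0 .
\ee

\section{The pairing scheme}

For $0\leq u\in L^1(\R^d)$, with $v/u=0$ where $v=0$, define
\be
J(u)=\frac18\int_k\frac vu+Q(u),\qquad c_*=\inf_uJ(u).
\ee

\emph{Theorem 1.} Let $\lambda=1$ and assume also $\varphi\geq0$. Then $0<c_*<\infty$, and for every $\veps>0$
\be\label{thm1}
e_P(\rho)=\tfrac12v(0)\rho^2-\tfrac12\varphi(0)\rho+c_*\rho^{2/3}+O(\rho^{1/3+\veps}).
\ee
There is a constant $d_*\in(0,\infty)$, depending only on $v$, such that $\rho'/\rho^{1/3}\to d_*$ as $\rho\to\infty$ for any pairing states with $\cE\leq e_P(\rho)+1$.

\emph{Example.} Let $d=3$ and $v(k)=v(0)e^{-a^2k^2}$. The functional $J$ is convex. Its Euler equation, $16u(k)^2\int_{k'}v(k-k')u(k')=v(k)$, is solved by a multiple of $\exp[-\frac12(\sqrt3-1)a^2k^2]$. Evaluating the Gaussian integrals,
\be
c_*=\frac{3\,v(0)}{2^{5/3}\,(6\sqrt3-9)^{1/2}\,(4\pi a^2)^2}.
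\ee

\emph{Proof of the theorem.} Since $J(\sqrt v)<\infty$, $c_*$ is finite. Partition momentum space into cubes $D$ of diameter $\kappa$, one of them centered at the origin. For $u\geq0$,
\be\label{cubes}
Q(u)\geq\frac{v(0)}2\sum_D\Big(\int_{k\in D}u\Big)^2 .
\ee
On the central cube $(\int\sqrt v)^2\leq\int u\int v/u$, and therefore $c_*>0$. Put $s=1+2h+2\chi\geq0$. Since $\int_kv=\varphi(0)$,
\be\label{exc}
\cE':=\cE-\tfrac12v(0)\rho^2+\tfrac12\varphi(0)\rho=\int_kk^2h+\tfrac12\varphi(0)\rho'+\frac{\rho_0}2\int_kvs+\tfrac12[Q(h)+Q(\chi)],
\ee
and each term on the right is nonnegative.

For the upper bound take $u$ with $J(u)\leq c_*+1/\rho$, and let $h=\rho^{1/3}u\,1_{|k|\leq K}$ and $\chi=-\sqrt{h(h+1)}$. By (\ref{cubes}) the first two terms of (\ref{exc}) are $\lesssim\rho^{1/3}$. Moreover $s\leq\min(1,1/4h)$ and $|\chi|\leq h+\frac121_{|k|\leq K}$. Hence
\be\label{pup}
\cE'\leq c_*\rho^{2/3}+CK^p\rho^{1/3}.
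\ee

For the lower bound take any state with $\cE\leq e_P+1$. By (\ref{exc}) and (\ref{pup}), $\rho'\leq C\rho^{2/3}$. Let $z=(h-\chi)/2$ and $y=\max(z-\frac14,0)$. Since $|\chi|\leq h+\frac12$, we have $0\leq y\leq h$ and $|z-y|\leq\frac14$. Furthermore, $s(1+4z)=(1+2h)^2-4\chi^2\geq1$, so $s\geq1/(4y+2)$. For the quadratic terms,
\be
\tfrac12[Q(h)+Q(\chi)]=\tfrac14Q(h+\chi)+Q(z),\qquad Q(z)\geq Q(y)-\tfrac12\varphi(0)\int_ky .
\ee
The inequality follows by expanding $Q(y+(z-y))$ and dropping $Q(z-y)$. Since $\int_ky\leq\rho'$, we find
\be\label{plow}
\cE'\geq\int_kk^2h+\tfrac14Q(h+\chi)+\frac{\rho_0}8\int_k\frac v{y+1/2}+Q(y).
\ee
Each term here is $O(\rho^{2/3})$, so replacing $\rho_0$ by $\rho$ costs $O(\rho^{1/3})$.

Set $u=\rho^{-1/3}y+u_1$ with $u_1=\min(\frac12\rho^{-1/3},\sqrt v)$. Then
\be
\int_ku_1\lesssim\rho^{-1/3},\qquad\frac vu\leq\frac{\rho^{1/3}v}{y+1/2}+u_1,\qquad Q(u)^{1/2}\leq\rho^{-1/3}Q(y)^{1/2}+C\int_ku_1 .
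\ee
The last two terms of (\ref{plow}) are thus at least $\rho^{2/3}J(u)-CK^p\rho^{1/3}$. With (\ref{pup}) this proves (\ref{thm1}), and also
\be\label{near}
\int_kk^2h+Q(h+\chi)+\rho^{2/3}[J(u)-c_*]\lesssim\rho^{1/3}.
\ee

It remains to study $\rho'$. Convexity of $1/u$ and the parallelogram law give
\be\label{par}
Q(u-u')\leq2[J(u)+J(u')-2c_*].
\ee
Take a smooth real even $\psi$ of integral 1, supported in a ball around the origin on which $\varphi\geq\varphi(0)/2$. For $R\geq1$ the Schwarz inequality in position space gives
\[
\Big|\int_k\hat\psi(k/R)f(k)\Big|\leq CR^{d/2}Q(f)^{1/2}.
\]
By (\ref{par}), $\int_k\hat\psi(k/R)u_j$ therefore has a limit $G(R)$ along a fixed minimizing sequence $u_j$ of $J$.

The function $h-\rho^{1/3}u$ differs from $(h+\chi)/2$ by at most $3/4$, and $|1-\hat\psi(k/R)|\leq Ck^2/R^2$. Using (\ref{near}) and (\ref{par}) we obtain
\be
|\rho^{-1/3}\rho'-G(R)|\lesssim R^d\rho^{-1/6}+R^{-2}.
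\ee
Choose $\rho=R^{6(d+2)}$ and apply this both to $R$ and to $R'\in[R,2R]$. It follows that $|G(R')-G(R)|\leq C/R$. Hence $G(R)$ has a finite limit $d_*$, and $\rho^{-1/3}\rho'\to d_*$. Finally, $(\int_k\sqrt v)^2\leq8J(u)\int_ku$ and $\int_ku\leq\rho^{-1/3}\rho'+o(1)$, so $d_*>0$. This proves the theorem.

\section{The controlled Jastrow scheme and the exact energy}

\subsection{Ground state energy}

Define
\be
\omega_k=\sqrt{k^4+2\lambda\rho v(k)k^2},\qquad I(\rho)=\frac12\int_k(\omega_k-k^2),\qquad\theta=\sqrt{\lambda/\rho}\,.
\ee
Bogoliubov's energy density is
\be
e_B(\rho)=\tfrac12\lambda v(0)\rho^2-\tfrac12\lambda\varphi(0)\rho+I(\rho).
\ee

\emph{Theorem 2.} Let $\varphi$ be a real even Schwartz function with $v\geq0$ and $v(0)>0$, and let $\veps,\delta\in(0,1)$. There is a constant $C$ such that, whenever $\rho\geq C$, $\rho^{-1}\leq\lambda\leq\rho^{1-\delta}$ and $L\geq2\rho^4$,
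\be\label{thm2}
\big|E/V-e_B(\rho)\big|\leq C\rho^\veps\sqrt{\lambda/\rho}\,.
\ee

\emph{Corollary.} Let $\lambda=1$. Uniformly in $L\geq2\rho^4$, and hence in the thermodynamic limit, $E/V=e_B(\rho)+O(\rho^{-1/2+\veps})$. In particular
\be\label{cor}
E/V=\tfrac12v(0)\rho^2-\tfrac12\varphi(0)\rho+c_B\rho^{1/2}+O(\rho^\veps),\qquad c_B=\int_k|k|\sqrt{v(k)/2}\,.
\ee
The density of particles with nonzero momentum in the ground state is at least $c\rho^{1/2}$.

\emph{Example.} For the Gaussian of Section III, $c_B=\sqrt{v(0)/2}/(\pi^2a^4)$. The next term of $e_B$, and therefore of the exact energy density, is asymptotic to $-(\ln\rho)^{5/2}/(20\pi^2a^5)$.

\emph{Remarks.} (i) Positivity of $\varphi$ is not needed in Theorem 2. When it holds, Theorem 1 and (\ref{cor}) show that $e_P$ exceeds the exact energy density by $c_*\rho^{2/3}-c_B\rho^{1/2}+O(\rho^{1/3+\veps})$.

(ii) Let $\lambda=1$ and $\rho_\mu=[\mu+\varphi(0)/2]/v(0)$. Since $I'(\rho)=O(\rho^{-1/2})$, completing the square shows that a density minimizing the thermodynamic limit of $E/V-\mu\rho$ equals $\rho_\mu+O(\mu^{-1/4+\veps})$. The density formula of Ref.~\cite{SS} thus holds for the true ground state. By the Corollary, the $\mu^{1/3}$ law for the uncondensed density does not.

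(iii) Since $I$ is of order $\sqrt{\lambda\rho}$, the error relative to $I$ is $O(\rho^{-1+\veps})$ in the whole range of couplings. We do not prove that this exponent is optimal.

\emph{Proof of the theorem.} We have $\rho^{-1}\leq\theta\leq\rho^{-\delta/2}$, and $\varphi_L(0)-\varphi(0)$ is negligible. By (\ref{Ef}) it suffices to compare $f[\lambda v]$ with $I$. Let $\cK$ be the set of lattice momenta with $0<|k|\leq K$. For $L\geq\rho^4$,
\be\label{riem}
I_L:=\frac1{2V}\sum_{k\in\cK}(\omega_k-k^2)\quad\mbox{satisfies}\quad|I_L-I|\lesssim\theta .
\ee
Indeed, for $|k|\leq2K$ the Lipschitz constant of $\omega_k^2$ is $\lesssim\lambda\rho$, so $\omega_k$ varies by $\lesssim(\lambda\rho/L)^{1/2}\leq\theta$ over a lattice cell. The region $|k|\geq K/2$ is negligible because $0\leq\omega_k-k^2\leq\lambda\rho v(k)$. The two bounds on $f[\lambda v]$ are proved in the next two subsections.

\subsection{Upper bound}

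We first treat a torus whose size is a power of $\rho$. On such a torus large density fluctuations can be excluded everywhere at once.

\emph{Lemma 1.} Let $N^{1/d}$ be an integer, $\rho^4\leq L\leq32\rho^4$ and $(2\rho)^{-1}\leq\lambda\leq2\rho^{1-\delta}$. For every $\gamma\in(0,\delta/10)$ we have $f[\lambda v]\leq I+C\rho^{5\gamma}\theta$.

\emph{Proof.} We choose $\alpha$ small compared with $\gamma$, and write $U=U[\lambda v]$ and $T=\rho^4$.

\emph{Step 1: the variational principle.} Let $\d X_j=b_j\d t+\sqrt2\d W_j$, with independent Brownian motions $W_j$, bounded adapted drifts $b_j$, and a deterministic $X(0)$. The Feynman-Kac formula, Girsanov's theorem and Jensen's inequality give \cite{BD}
\be
-\ln\big(e^{-TH[\lambda v]}1\big)(X(0))\leq\int_0^T\Ex\,{\cal C}(t)\d t,\qquad{\cal C}=U(X)+\frac14\sum_j|b_j|^2 .
\ee
Since $U\geq0$, the kernel of $e^{-H[\lambda v]}$ is bounded by the free heat kernel at time 1, and hence by 1. Therefore $e^{-TH[\lambda v]}1\leq V^Ne^{-(T-1)Vf[\lambda v]}$ pointwise. By (\ref{triv}), $f[\lambda v]\leq C\lambda\rho$, and we conclude that
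\be\label{control}
f[\lambda v]\leq\frac1V\sup_{t\leq T}\Ex\,{\cal C}(t)+C\rho^{-2}.
\ee

\emph{Step 2: the drift.} Put $\Omega_k=\omega_k$ on $\cK$ and $\Omega_k=k^2$ elsewhere. Let $c_k=(\Omega_k-k^2)/|k|$, so that $0\leq c_k\leq C\sqrt{\lambda\rho}$. Define the real vector field
\be
b^0(x)=-\frac iN\sum_{k\in\cK}c_k\frac k{|k|}\,\nu_ke^{ik\cdot x}.
\ee
Its value at $x_j$ is $2\nabla_j\ln\Psi_J$ for the Jastrow function
\[
\Psi_J=\exp\Big[-\frac1{4N}\sum_{k\in\cK}\Big(\frac{\omega_k}{k^2}-1\Big)|\nu_k|^2\Big].
\]

Fix an integer $\bar r\geq2+5/\delta$. For $1\leq r\leq2\bar r$ let $P_r$ be the Fourier projection onto the cube $|k|_\infty\leq2rK$. Its norm on $L^\infty$ is a Lebesgue constant, which is $O(\ln^d\rho)$ and so $\lesssim1$. Put $\xi=\nu/\rho-1$ and $D_r=\|P_r\xi\|_\infty$. Let $\cG$ be the set of configurations with
\be\label{good}
D_2<\rho^{\gamma-1/2},\qquad\|b^0\|_\infty<\rho^\gamma\theta^{1/2}.
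\ee

On the range of $P_1$ define $\cR g=P_1(\xi g)=P_1(gP_2\xi)$. This operator is self-adjoint on $L^2$ with norm at most $D_2$. On the closure of $\cG$ its norms on $L^2$ and on $L^\infty$ are both at most $1/2$. There we set $b=(1+\cR)^{-1}b^0$, which depends smoothly on the configuration and satisfies
\be\label{lin}
P_1(b\,\nu)=\rho\,b^0,\qquad\|b\|_\infty\leq\beta:=2\rho^\gamma\theta^{1/2}\leq\rho^{-\delta/8}.
\ee

Start the particles on the cubic lattice of spacing $\rho^{-1/d}$. Then initially $\nu_k=0$ for $0<|k|_\infty\leq4\bar rK$. Take $b_j=b(X_j)$ until the first exit time $t_*$ from $\cG$, and $b_j=0$ afterwards. By It\^o's formula the martingale part of $\nu_k$ obeys
\be\label{mart}
\d\cM_k=-i\sqrt2\sum_je^{-ik\cdot X_j}k\cdot\d W_j,\qquad\d\cM_k\d\cM_{k'}=-2k\cdot k'\,\nu_{k+k'}\d t .
\ee
The first relation in (\ref{lin}) makes the equations of the low modes linear:
\be\label{OU}
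\d\nu_k=-\Omega_k\nu_k\d t+\d\cM_k\qquad(0<|k|_\infty\leq2K,\ t<t_*).
\ee

\emph{Step 3: the event $t_*\leq T$ has negligible probability.} On the closure of $\cG$ we have the rough bound
\be\label{rough}
D_r\lesssim1\qquad(r\leq2\bar r).
\ee
To see this, note that $\zeta(k/(4\sqrt d\,\bar rK))$ equals 1 on all the cubes and that its kernel is bounded in modulus by $CK^dm$. As $\nu$ is a positive measure, $\|P_r\nu\|_\infty\lesssim\|m*\nu\|_\infty=\|m*P_2\nu\|_\infty\leq C\rho$.

Consider a real field $N^{-1}\sum_{k\neq0}g_k\nu_ke^{ik\cdot x}$, with $g$ supported in the cube of index $\bar r$. Apply Duhamel's formula to each mode with the rate $\Omega_k$. The initial term vanishes. The noise term at $(t,x)$, for $t\leq t_*$, is
\be
\frac{\sqrt2}N\sum_j\int_0^{t\wedge t_*}G_{t-s}(X_j(s))\cdot\d W_j(s),\qquad G_u(y)=-i\sum_kk\,g_ke^{-u\Omega_k}e^{ik\cdot(x-y)}.
\ee
By (\ref{rough}), $\int|G_u|^2\d\nu\lesssim\rho\|G_u\|_2^2$ before $t_*$. For fixed $(t,x)$ the quadratic variation of this stochastic integral is therefore
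\be
\lesssim\frac1N\sum_{k\neq0}|g_k|^2\frac{k^2}{\Omega_k}.
\ee
This is $\lesssim1/\rho$ for the field $P_r\xi$, $r\leq\bar r$. It is $\lesssim\theta$ for each component of $b^0$, because $c_k^2k^2/\Omega_k\leq\Omega_k\lesssim\sqrt{\lambda\rho}$ on $\cK$. By the exponential martingale inequality, the integral exceeds $K$ times the square root of its variation bound with probability at most $2e^{-K^2/2}$.

By (\ref{OU}), $b^0$ has no further Duhamel term. For $P_r\xi$ there is one, coming from the modes outside the first cube. Since $(P_r-P_1)b=0$, it equals
\be\label{mid}
-\int_0^t{\rm div}\,e^{(t-s)\Delta}(P_r-P_1)\big(b\,P_{r+1}\xi\big)(s)\d s .
\ee
We may insert $1-\zeta(k)$ here. The kernel of the multiplier $k\,e^{-uk^2}(1-\zeta(k))$ has $L^1$ norm at most $Cu^{-1/2}e^{-u/2}$. Thus the supremum norm of (\ref{mid}) is $\lesssim\beta D^*_{r+1}$, where the star denotes the supremum over times up to $t_*\wedge T$.

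Now take a union bound over a grid of points $(t,x)$ of mesh $\rho^{-a}$, with $a$ a large constant. The number of points is polynomial in $\rho$. Outside another event of negligible probability, no particle moves by more than $\rho^{-a/3}$ during a time step. The fields are Lipschitz in $x$ and $X$ with polynomially bounded constants, so the estimates extend from the grid to all $x$ and all $t\leq t_*\wedge T$. Except with negligible probability we therefore have
\be
\|b^0\|^*_\infty\lesssim\theta^{1/2},\qquad D_r^*\lesssim\rho^{-1/2}+\beta D^*_{r+1}\quad(2\leq r<\bar r).
\ee
For small $\alpha$ the coefficient $CK^p\beta$ is at most $\rho^{-\delta/10}$. Iterating $\bar r-2$ times and using (\ref{rough}) gives $D_2^*\lesssim\rho^{-1/2}$. Both inequalities (\ref{good}) then hold strictly at time $t_*\wedge T$, which means that $t_*>T$.

\emph{Step 4: the cost.} All modes $\nu_k$ and all coefficients below are bounded by powers of $\rho$, and $\Omega_k\geq(2\pi/L)^2$. By Step 3 we may therefore use (\ref{OU}) in expectations for all $t\leq T$, at the price of negligible errors, which we do not display. From (\ref{mart}),
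\be\label{second}
\frac{\d}{\d t}\Ex|\nu_k|^2=-2\Omega_k\Ex|\nu_k|^2+2k^2N,\qquad\mbox{so}\qquad\Ex|\nu_k|^2\leq\frac{Nk^2}{\Omega_k}\leq N .
\ee
Let $k_1,k_2\in\cK$ and $k_3=-k_1-k_2\neq0$. All three lie in the first cube, and the third moment $\Gamma=\Ex\,\nu_{k_1}\nu_{k_2}\nu_{k_3}$ satisfies
\be
\frac{\d\Gamma}{\d t}=-(\Omega_{k_1}+\Omega_{k_2}+\Omega_{k_3})\Gamma-2\sum_{\rm cyclic}k_1\cdot k_2\,\Ex|\nu_{k_3}|^2,\qquad\Gamma(0)=0 .
\ee
Since $\Omega_k\geq c_k|k|$, it follows that
\be\label{third}
c_{k_1}c_{k_2}|\Gamma|\lesssim\frac{Nc_{k_1}c_{k_2}}{\Omega_{k_1}+\Omega_{k_2}}\leq\frac N2\sqrt{\frac{c_{k_1}c_{k_2}}{|k_1||k_2|}}\leq\frac{CN\sqrt{\lambda\rho}}{\sqrt{|k_1||k_2|}}.
\ee

Before $t_*$, the operator inequality $(1+\cR)^{-1}\leq1-\cR+2D_2^2$ gives
\be\label{cost}
\sum_j|b_j|^2=\rho\,\big(b^0,(1+\cR)^{-1}b^0\big)\leq\rho\|b^0\|_2^2-\rho\int|b^0|^2P_1\xi\d x+2\rho D_2^2\|b^0\|_2^2 .
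\ee
The last term is at most $2V\rho^{4\gamma}\theta$ by (\ref{good}). By (\ref{third}), the expectation of the middle term is in modulus
\be
\lesssim\frac{\rho V}{N^3}\,N\sqrt{\lambda\rho}\,\Big(\sum_{k\in\cK}|k|^{-1/2}\Big)^2\lesssim V\theta .
\ee
The modes $|k|>K$ contribute negligibly to $U$. By (\ref{second}), the remaining part of the cost satisfies
\be
\Ex\Big[\frac\rho4\|b^0\|_2^2+U\Big]\leq\sum_{k\in\cK}\frac{(\omega_k-k^2)^2+(\omega_k^2-k^4)}{4\omega_k}=VI_L .
\ee
Together with (\ref{control}) and (\ref{riem}) this proves the lemma.

\emph{Lemma 2.} Under the hypotheses of Theorem 2, $f[\lambda v]\leq I+C\rho^\veps\theta$.

\emph{Proof.} We use a variant of the standard passage from periodic to localized states. Write $L=q\ell$ with an integer $q\geq2$ and $\rho^4\leq\ell\leq2\rho^4$. Let $\tilde N=\lfloor\rho^{1/d}\ell\rfloor^d$ and $\tilde\rho=\tilde N/\ell^d$, so that $0\leq\rho-\tilde\rho\leq C\rho/\ell$. Let $\Psi$ be the ground state of $\tilde N$ particles on the torus of side $\ell$, extended periodically. Lemma 1 applies to it, and $I(\tilde\rho)\leq I(\rho)$.

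Let $\pi(x-y)$ be the pair density of $\Psi$. By (\ref{triv}), $\sigma_0\leq C$ in $\Psi$. By (\ref{nvar}) and translation invariance, $\langle n(x)n(y)\rangle\leq C\rho^2$. Hence the integral of $\pi$ over any unit ball is at most $C\rho^2$.

Choose a smooth real $g$ supported in $[-1,\ell+1]^d$ and equal to 1 on $[1,\ell-1]^d$, with $|\nabla g|\leq C$ and $\sum_{y\in\ell\Z^d}g(x+y)^2=1$. The function $\Psi\prod_jg(x_j)$ is normalized. Its kinetic energy exceeds that of $\Psi$ by $\tilde\rho\int|\nabla g|^2\leq C\rho\ell^{d-1}$. On the large torus take the product of its $q^d$ translates by $\ell\Z^d$, each with its own group of particles. Put the remaining $(\rho-\tilde\rho)V$ particles in the constant function.

The mean density of this state is constant. So $\langle U[\lambda v]\rangle=(\lambda/2V)\sum_kv(k){\rm Var}(\nu_k)$, and this is additive over the groups. Each remaining particle contributes at most $C\lambda$. Each group contributes
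\be
\frac\lambda2\Big[\tilde N\varphi_L(0)+\int_{\R^d}\varphi(z)\big(\pi(z)-\tilde\rho^2\big)O(z)\d z\Big],\qquad O(z)=\sum_{y\in L\Z^d}\int g(x)^2g(x-z-y)^2\d x .
\ee
The potential energy of $\Psi$ on the small torus is the same expression with $\varphi_\ell(0)$ in place of $\varphi_L(0)$ and $\ell^d$ in place of $O(z)$. Since $0\leq\ell^d-O(z)\leq C(1+|z|)\ell^{d-1}$, the two differ by at most $C\lambda\rho^2\ell^{d-1}$. The total additional energy per volume is at most $C(\rho+\lambda\rho^2)/\ell\leq C/\rho\leq C\theta$. Taking $5\gamma\leq\veps$ proves the lemma.

\subsection{Lower bound}

The first lemma of this subsection is a consequence of Puff's sum rule \cite{Puff}. We derive it in the form needed here.

\emph{Lemma 3.} Let $w$ be real, even and finitely supported, of any sign, with $w(0)=0$. In the ground state of $H[w]$, for $k\neq0$,
\be\label{puff}
\frac{k^4}{S(k)^2}\leq k^4+2\rho k^2w(k)+\frac{12k^2\tau}\rho+\frac2V\sum_q\frac{(k\cdot q)^2}{k^2}\,w(q)\,[S(q+k)-S(q)].
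\ee

\emph{Proof.} Let $\Psi$ be the ground state, which is smooth, and let
\[
M_l=N^{-1}\big(\nu_k\Psi,(H[w]-Vf[w])^l\nu_k\Psi\big).
\]
Then $M_0=S(k)$ and $M_1=k^2$. H\"older's inequality $M_1^3\leq M_0^2M_3$ gives $k^4/S(k)^2\leq M_3/k^2$.

With $p_j=-i\nabla_j$, put $Z=[H[w],\nu_k]=\sum_je^{-ik\cdot x_j}(k^2-2k\cdot p_j)$. We have $Z^*=-[H[w],\nu_{-k}]$, and the moments for $k$ and $-k$ coincide. Hence $2NM_3=\langle[Z^*,[H[w],Z]]\rangle$.

The kinetic part of this double commutator is
\be
\sum_j\big[(k^2-2k\cdot p_j)^3+(k^2+2k\cdot p_j)^3\big]=2Nk^6+24k^2\sum_j(k\cdot p_j)^2 .
\ee
The potential part is $4\partial_+\partial_-U[w]$, where $\partial_\pm=\sum_je^{\pm ik\cdot x_j}k\cdot\nabla_j$. Using $\partial_\pm\nu_q=-i(k\cdot q)\nu_{q\mp k}$ and the evenness of $w$,
\be
\partial_+\partial_-U[w]=\frac1V\sum_q(k\cdot q)^2w(q)\big(|\nu_{q+k}|^2-|\nu_q|^2\big).
\ee
The term containing $|\nu_0|^2=N^2$ produces $2\rho k^2w(k)$ in (\ref{puff}). The others produce the last sum, by the convention $S(0)=0$. This proves the lemma.

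\emph{Lemma 4.} There is $\Lambda=CK^{2d+2}\geq1$ such that $\sigma\leq\Lambda(1+\tau+\sigma_0)$ in every normalized state $\Phi$.

\emph{Proof.} Let $\hat g(k)=\zeta(k/2K)-\zeta(2k/\kappa)$. It vanishes near $k=0$ and equals 1 for $\kappa\leq|k|\leq2K$. Thus $g={\rm div}\,a$ for the Schwartz field $a=\nabla\Delta^{-1}g$, and $|a|,|g|,|\nabla g|\leq Bm$ with $B=CK^{d+1}$.

Fix $x$ and let $Y=(g*\nu)(x)$ and $n=n(x)>0$, so that $|Y|\leq Bn$. Since $Y=-\sum_j{\rm div}_j\,a(x-x_j)$, integration by parts gives
\be
\Big\langle\frac{Y^2}n\Big\rangle=\sum_j\int a(x-x_j)\cdot\nabla_j\Big(\frac Yn|\Phi|^2\Big).
\ee
The terms in which the derivative falls on $Y/n$ are bounded by $CB^2$, because $\sum_jm(x-x_j)^2\leq Cn$. By the Schwarz inequality the other term is at most
\[
2B\Big\langle\frac{Y^2}n\Big\rangle^{1/2}\Big(\sum_j\int m(x-x_j)|\nabla_j\Phi|^2\Big)^{1/2}.
\]
Consequently the average of $\langle Y^2/n\rangle$ over $x$ is at most $CB^2(1+\tau)$.

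Next, $Y^2\leq\bar nY^2/n+B|Y||n-\bar n|$, which implies
\be
Y^2\leq2\bar n\,Y^2/n+B^2(n-\bar n)^2 .
\ee
By Parseval's identity the average of $\langle Y^2\rangle$ over $x$ is at least $\rho(\sigma-\sigma_0)$. The lemma now follows from (\ref{nvar}).

\medskip
We complete the proof of the theorem by switching on the interaction level by level. A small attraction is added at the start and removed along the way. Its removal produces a positive multiple of $\sigma$, which absorbs the last term of (\ref{puff}).

Let $u=\lambda v1_\cK$ and $t_1=\lambda\max v$. With a number $1\leq A\lesssim1$ to be fixed below, set
\be
\eta(t)=A\rho^{-3/2}(\sqrt{t_1}-\sqrt t),\qquad t_0=\Lambda\eta(0),\qquad w_t=\min(u,t)-\eta(t)1_{0<|k|\leq2K}
\ee
for $t_0\leq t\leq t_1$, and let $F(t)=f[w_t]$. Since $w_{t_1}\leq\lambda v$, we have $f[\lambda v]\geq F(t_1)$.

Note that $\rho t_0\lesssim\theta\leq\rho^{-\delta/2}$ and $\lambda\rho\geq1$. For small $\alpha$ and large $\rho$ it follows that $\rho t_0\leq1$ and $t_0\leq\lambda v(0)/2$. By Lemma 4, in every state
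\be
\frac{\langle H[w_t]\rangle}V\geq\tau+\frac{\rho t_0}2\sigma_0-\frac{\rho\eta(0)}2\Lambda(1+\tau+\sigma_0)\geq\frac\tau2-\frac{\rho t_0}2 .
\ee
Combining this with (\ref{triv}), we obtain in the ground state of $H[w_t]$
\be\label{apri}
F(t_0)\geq-\rho t_0/2,\qquad\tau\leq CK^d\rho t .
\ee

Let $k\in\cK$ with $u(k)>t$, so that $w_t(k)\leq t$. The last sum in (\ref{puff}) has two kinds of positive contributions. The first comes from $\min(u(q),t)S(q+k)$, where $|q|\leq K$ and $|q+k|\leq2K$. The second comes from $\eta(t)S(q)$, where $|q|\leq2K$. Since $\eta(t)\leq t_0\leq t$, their total is at most $10K^2t\sigma$. With (\ref{apri}),
\be
\frac{k^4}{S(k)^2}\leq k^2(k^2+2\rho t)+CK^{d+2}\,t\,(1+\sigma).
\ee
Convexity of $x^{-1/2}$ then yields
\be\label{Slow}
\rho S(k)\geq\frac{\rho|k|}{\sqrt{k^2+2\rho t}}-\frac{CK^{d+2}(1+\sigma)}{|k|\sqrt{\rho t}}.
\ee

The function $F$ is Lipschitz. By the Hellmann-Feynman theorem, for all but finitely many $t$,
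\be
F'(t)=\frac\rho{2V}\sum_{k:\,u(k)>t}S(k)+\frac{A\sigma}{4\sqrt{\rho t}}.
\ee
We use (\ref{Slow}) on $\cK'=\{k\in\cK:|k|\geq1/\rho\}$, and $S\geq0$ on the other modes. In every dimension $V^{-1}\sum_{\cK'}|k|^{-1}\lesssim1$. Hence there is a number $1\leq A_0\lesssim1$, independent of $A$, such that
\be
F'(t)\geq\frac1{2V}\sum_{k\in\cK':\,u(k)>t}\frac{\rho|k|}{\sqrt{k^2+2\rho t}}-\frac{A_0(1+\sigma)}{\sqrt{\rho t}}+\frac{A\sigma}{4\sqrt{\rho t}}.
\ee
Choose $A=4A_0$, so that $\sigma$ cancels.

For each $k\in\cK'$,
\be
\int_{t_0}^{t_1}\frac{\rho|k|\,1_{u(k)>t}}{\sqrt{k^2+2\rho t}}\d t=\omega_k-|k|\sqrt{k^2+2\rho\min(u(k),t_0)}\geq\omega_k-k^2-\rho t_0 .
\ee
Moreover $\int_0^{t_1}(\rho t)^{-1/2}\d t\leq C\theta$. The modes with $|k|<1/\rho$ contribute at most $C\theta$ to $I_L$, since $\omega_k-k^2\leq C|k|\sqrt{\lambda\rho}$. Integrating from $t_0$ to $t_1$ and using (\ref{apri}), we obtain
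\be
f[\lambda v]\geq F(t_1)\geq I_L-CK^p\theta .
\ee
With (\ref{riem}) and Lemma 2 this proves Theorem 2.

\subsection{Third term and uncondensed density}

\emph{Proof of the Corollary.} For $\lambda=1$,
\[
0\leq|k|\sqrt{2\rho v}-(\omega_k-k^2)\leq\min\big(k^2,|k|\sqrt{2\rho v}\big).
\]
The integral of the right side is $\lesssim1$, which gives (\ref{cor}). In particular $f[v]\leq C\rho^{1/2}$, and by (\ref{triv}) the ground state has $\sigma_0\leq C\rho^{-1/2}$.

We now use a number-conserving form of the uncertainty inequality of Pitaevskii and Stringari \cite{PS}. Let $N_k=a_k^*a_k$ and $Y_k=a_k^*a_0-a_0^*a_{-k}$ for $k\neq0$. Then $[\nu_k,Y_k]=2N_0-N_k-N_{-k}$. In the ground state $\Psi$ we have $\langle N_k\rangle=\langle N_{-k}\rangle$, and both $\|Y_k\Psi\|$ and $\|Y_k^*\Psi\|$ are at most $2\sqrt{N(\langle N_k\rangle+1)}$. The Schwarz inequality gives
\be
\langle N_0-N_k\rangle\leq2N\sqrt{S(k)(\langle N_k\rangle+1)} .
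\ee
If the uncondensed density $\rho'=\langle N-N_0\rangle/V$ exceeds $\rho/4$, there is nothing to prove. Otherwise the left side is at least $N/2$, so $\langle N_k\rangle+1\geq1/(16S(k))$. Summing over $0<|k|\leq\kappa$ and using the convexity of $1/S$, we find $\rho'+C\geq c/\sigma_0\geq c'\rho^{1/2}$. This proves the Corollary.

\section{Summary}

For a fixed Schwartz interaction of nonnegative Fourier transform, we have shown that the exact ground state energy density of a homogeneous Bose gas differs from Bogoliubov's expression by $O(\rho^{-1/2+\veps})$ at high density. The estimate is uniform in the volume, holds in every dimension, and extends to all couplings with $\rho^{-1}\leq\lambda\leq\rho^{1-\delta}$. The upper bound comes from a corrected Jastrow drift. The lower bound comes from the third-moment sum rule, integrated along a suitable path of interactions.

For nonnegative interactions, the best pairing product states reproduce the first two terms of the energy but not the third. They give $c_*\rho^{2/3}$ in place of $c_B\rho^{1/2}$, because of the terms $Q(h)$ and $Q(\chi)$ in (\ref{func}). These terms also hold their uncondensed density at $d_*\rho^{1/3}$, below the lower bound $c\rho^{1/2}$ obeyed by the true ground state. We have not determined the first correction to Bogoliubov's formula, nor an upper bound on the true uncondensed density.

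\end{document}
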